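\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{defi}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Mass transportation on sub-Riemannian structures in dimension five, in corank two, and for generic distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Monge problem for the squared sub-Riemannian distance in the presence of singular minimizing geodesics. For an absolutely continuous source measure, we prove existence and uniqueness of the optimal map on every complete smooth structure of dimension at most five, on every such structure of corank at most two, and for generic distributions of any rank in any dimension. Neither analyticity nor a constant growth vector is required. We also show that almost every point is transported along a unique minimizing geodesic, and that this geodesic is normal.
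\end{abstract}

\section*{Introduction}

Let $M$ be a smooth connected manifold of dimension $n\geq 2$, without boundary. Let $\mu,\nu$ be Borel probability measures on $M$ and let $c\geq 0$ be a continuous function on $M\times M$. The Monge problem asks for a measurable map $T$ with $T_\sharp\mu=\nu$ which minimizes $\int c(x,T(x))\dd\mu(x)$. In Kantorovich's relaxation, one minimizes $\int c\dd\alpha$ over the transport plans $\alpha$, that is, the probability measures on $M\times M$ with marginals $\mu$ and $\nu$. An optimal plan always exists \cite{Vil08}, and the question is whether it is carried by a graph. When $\mu$ is absolutely continuous and $c$ is the squared Euclidean or Riemannian distance, the answer is positive, by the theorems of Brenier \cite{Br91} and McCann \cite{Mc01}.

In this paper, $(\Delta,g)$ is a smooth sub-Riemannian structure of rank $m$ on $M$. Thus $\Delta$ is a totally nonholonomic subbundle of $TM$ of rank $m$, and $g$ is a metric on $\Delta$. We assume that the associated distance $d_{SR}$ is complete, and we take
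$$c(x,y):=\tfrac12\, d_{SR}^2(x,y).$$
Minimizing geodesics are parametrized on $[0,1]$ with constant speed. By completeness, any two points are joined by one. We write $\Delta^k(x)$ for the span at $x$ of the brackets of length at most $k$ of sections of $\Delta$, and $\cL^n$ for the Lebesgue measure in charts.

We need some standard facts, for which we refer to \cite{ABB20,Rif14}. A nonconstant minimizing geodesic $\gamma$ from $y$ to $x$ is an embedded arc, so $\Delta$ has an orthonormal frame $X_1,\dots,X_m$ in a neighborhood of it. Let $u\in L^2:=L^2([0,1],\R^m)$ be the control of $\gamma$. For $v$ close to $u$, let $\gamma_v$ solve $\dot\gamma_v=\sum_i v_iX_i(\gamma_v)$ with $\gamma_v(0)=y$. The end-point mapping $E(v):=\gamma_v(1)$ is smooth, and
\begin{equation}\label{energy}
c(E(v),y)\leq\tfrac12\|v\|^2,\qquad\text{with equality for } v=u.
\end{equation}
Set $h_i(p):=p\cdot X_i$ on $T^*M$. Each $\lambda\in T_x^*M$ is the final value of a lift $p(\cdot)$ of $\gamma$ which solves $\dot p=\sum_i u_i\vec h_i(p)$, and
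\begin{equation}\label{adjoint}
\lambda\cdot d_uE(\delta)=\int_0^1\sum_i\delta_i(t)\,h_i(p(t))\dd t,\qquad\forall\delta\in L^2 .
\end{equation}
If $\lambda\neq0$ and $\lambda\cdot d_uE=0$, the lift is called abnormal and $\gamma$ is called singular. If $\lambda\cdot d_uE=\langle u,\cdot\rangle$, then $p(\cdot)$ is a trajectory of the Hamiltonian $\frac12\sum_i h_i^2$ and $\gamma$ is called normal. In that case $\gamma$ is determined by $\lambda$, since $\gamma(t)=\exp_x(-(1-t)\lambda)$. Constant paths count as normal.

\medskip

The Monge problem for this cost was solved in the Heisenberg groups by Ambrosio and Rigot \cite{AR04}. Agrachev and Lee \cite{AL09} and Figalli and Rifford \cite{FR10} then treated structures whose distance is locally Lipschitz in charts, away from the diagonal and from a negligible set. Their results cover two-generating and medium-fat distributions, distributions of corank one, and generic distributions of rank at least three. Singular minimizing geodesics can destroy this regularity, and in rank two they typically issue from every point as soon as $n\geq4$. Badreddine \cite{Ba19} solved the problem in one such case: the structure is analytic, $n=4$, $m=2$, the space $\Delta^2(x)$ has dimension three at every point, and the measures have compact support. That proof combines a volume estimate for the line field of singular curves with the method of Cavalletti and Huesmann \cite{CH15}. We know of no later extension. Han and Zhu \cite{HZ26}, in October 2026, describe the problem as open in higher step and cite this theorem as the known case.

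\medskip

To state our result, we set, for $x\in M$ and $v\in\Delta(x)$,
$$S(x,v):=\Delta^2(x)+\mathrm{Span}\bigl\{[X,[Y,Z]](x)\ \big|\ X,Y,Z\text{ sections of }\Delta,\ Z(x)=v\bigr\}.$$
Modulo $\Delta^2(x)$, the vector $[X,[Y,Z]](x)$ depends only on the values of $X,Y,Z$ at $x$. If $m=2$ and $v\neq0$, then $S(x,v)=\Delta^3(x)$.

\begin{defi}
A nonconstant minimizing geodesic $\gamma$ is called flat if it has an abnormal lift $p(\cdot)$ such that $p(t)$ annihilates $S(\gamma(t),\dot\gamma(t))$ for almost every $t$.
\end{defi}

In other words, the lift satisfies the Goh condition and its generalized Legendre form vanishes identically. The main result is the following.

\begin{thm}\label{main}
Let $(\Delta,g)$ be a complete smooth sub-Riemannian structure of rank $m$ on $M$. Let $\mu,\nu$ be probability measures admitting a transport plan of finite cost, with $\mu$ absolutely continuous with respect to $\cL^n$. Assume that $\mu$-almost every $x$ satisfies at least one of the following conditions:
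\begin{enumerate}[\rm(H1)]
\item no flat minimizing geodesic ends at $x$;
\item $\Delta^2(x)$ has codimension at most one;
\item $m=2$ and $\Delta^3(x)$ has codimension at most one.
\end{enumerate}
Then the optimal plan is unique and is induced by a map $T$. Moreover, for $\mu$-almost every $x$, exactly one minimizing geodesic joins $x$ and $T(x)$, and it is normal.
\end{thm}

\begin{cor}\label{cases}
In each of the following cases, $\cL^n$-almost every point satisfies one of {\rm(H1)--(H3)}, so that Theorem \ref{main} applies to every absolutely continuous $\mu$:
\begin{enumerate}[\rm(i)]
\item $n\leq5$;
\item $m\geq n-2$;
\item $S(x,v)=T_xM$ for almost every $x$ and every $v\in\Delta(x)\setminus\{0\}$;
\item $\Delta$ belongs to a certain open and dense subset, for the Whitney $C^\infty$ topology, of the set of distributions of rank $m\geq2$. Here $n$ and the complete metric $g$ are arbitrary.
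\end{enumerate}
\end{cor}

The structures of \cite{Ba19} satisfy (H2) at every point. Case (i) removes the assumptions of analyticity, growth, rank and compact support from that theorem, and gains one dimension. It includes the Cartan group. It also includes, for any complete metric, the distribution on $\R^4$ of Lerario, Rizzi and Tiberio \cite{LRT26}, whose singular curves from one point fill the whole space. Case (iv) is new in rank two. Theorem \ref{main} does not settle the problem for all structures: for instance, the free Carnot group of rank three and step three satisfies none of (H1)--(H3).

The proof also yields the minimizing Sard property.

\begin{cor}\label{sard}
Assume that $\cL^n$-almost every point satisfies one of {\rm(H1)--(H3)}, and let $y\in M$. Then almost every $x$ is joined to $y$ by exactly one minimizing geodesic, and this geodesic is not singular.
\end{cor}

Rifford \cite{Rif23} proved the minimizing Sard property when the minimizing paths to almost every point have Goh-rank at most one. This covers cases (ii) and (iv). Cases (i) and (iii) allow paths of larger Goh-rank.

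\medskip

Our proof uses neither non-branching nor measure contraction, both of which can fail for smooth structures \cite{MR20,RZ26}. We use the second variation of the end-point mapping, and in one direction the third, to bound the Kantorovich potential from above on a thin cone of directions. We then show that such one-sided bounds produce, at almost every point, a covector which is a Lagrange multiplier for all the optimal geodesics at once.

Several ingredients have antecedents. The relation between the second variation and the Goh and Legendre conditions is classical \cite{AS96}, and it was applied to optimal transport in \cite{AL09}. Third-order bracket conditions appear in \cite{BMP20}. One-sided differentiability along lines was brought to the minimizing Sard problem in \cite{Rif23}. Our Proposition \ref{P1} is modeled on the almost everywhere differentiability of functions which are monotone with respect to a cone \cite{CC87}.

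Section \ref{strategy} states the two propositions on which the proof rests. They are proved in Sections \ref{secP1} and \ref{secP2}. Theorem \ref{main} and its corollaries are deduced in Section \ref{secend}.

\section{Strategy of proof}\label{strategy}

Let $K\subset M$ be compact and let $\psi:K\to\R$ be continuous. We consider the continuous function
\begin{equation}\label{potential}
f(x):=\min_{y\in K}\bigl\{c(x,y)-\psi(y)\bigr\},\qquad x\in M,
\end{equation}
and we denote by $\Gamma(x)$ the set of points where the minimum is attained. A minimizing geodesic $\gamma$ is said to be \emph{optimal for} $x$ if $\gamma(0)\in\Gamma(x)$ and $\gamma(1)=x$. By Kantorovich duality, our task is to show that almost every point has only one optimal geodesic.

We first discard a negligible set. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{growth}
For almost every $x\in M$ and every $k\geq1$, either $\Delta^k(x)=T_xM$ or $\Delta^{k+1}(x)\neq\Delta^k(x)$.
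\end{lem}

\begin{defi}
A point $x$ is called admissible if it satisfies {\rm(H1)}, or {\rm(H2)} together with $\Delta^3(x)=T_xM$, or {\rm(H3)} together with $\Delta^4(x)=T_xM$.
\end{defi}

By Lemma \ref{growth}, almost every point which satisfies one of (H1)--(H3) is admissible.

Cover $M$ by countably many charts, each carrying a frame $X_1,\dots,X_m$ of $\Delta$. In each chart, consider all the $n$-tuples $Y=(Y_1,\dots,Y_n)$ of iterated brackets $[X_{i_1},[\dots,X_{i_k}]\dots]$ which begin with $X_1,\dots,X_m$. We regard each tuple as a frame of $TM$ on the open set where its fields are independent. This gives a countable family $\mathcal F$ of local frames. For every $x$, some $Y\in\mathcal F$ is \emph{adapted at} $x$, meaning that each $\Delta^k(x)$ is spanned by an initial segment of $Y_1(x),\dots,Y_n(x)$.

Given a frame $Y$ and $\xi\in\R^n$, we set $Y_\xi:=\sum_i\xi_iY_i$ and denote by $\Phi^s_\xi$ the local flow of $Y_\xi$. For a continuous function $f$, we write
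$$D^+_\xi f(x):=\limsup_{s\downarrow0}\frac{f(\Phi^s_\xi(x))-f(x)}{s}.$$
Below, $|\cdot|$ is the Euclidean norm of the chart.

\begin{defi}
A vector $\xi\neq0$ is called wide for $f$ at $x$ if there is an integer $k\geq1$ such that
\begin{equation}\label{wide}
f(z)\leq f(x)+ks\qquad\text{whenever } 0<s<1/k\ \text{ and }\ |z-\Phi^s_\xi(x)|<s^{7/4}.
\end{equation}
\end{defi}

All that matters about the exponent $7/4$ is that it lies strictly between $3/2$ and $2$. Our first proposition involves no sub-Riemannian geometry.

\begin{pro}\label{P1}
Let $Y$ be a smooth frame and $f$ a continuous function on an open set $U\subset\R^n$. For almost every $x\in U$ at which some $\xi\in\Q^n\setminus\{0\}$ is wide, there is a covector $p_x\in T^*_xU$ such that
$$p_x\cdot Y_\xi(x)\leq D^+_\xi f(x),\qquad\forall\xi\in\Q^n.$$
\end{pro}

The second proposition provides wide directions close to every first-order variation of a geodesic.

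\begin{pro}\label{P2}
Let $x$ be admissible and let $Y\in\mathcal F$ be adapted at $x$. Let $\gamma$ be a nonconstant minimizing geodesic from $y$ to $x$, with control $u$. For every $\delta_0\in L^2$ and every $\varepsilon>0$, there is $\xi\in\Q^n\setminus\{0\}$ such that $|Y_\xi(x)-d_uE(\delta_0)|<\varepsilon$ and
$$c(z,y)\leq c(x,y)+s\bigl(\langle u,\delta_0\rangle+\varepsilon\bigr)$$
for all small $s>0$ and all $z$ with $|z-\Phi^s_\xi(x)|<s^{7/4}$.
\end{pro}

Together, the two propositions force $p_x\cdot d_uE=\langle u,\cdot\rangle$ for every nonconstant geodesic which is optimal for $x$. Since $p_x$ does not depend on the geodesic, uniqueness follows.

\section{Proof of Proposition \ref{P1}}\label{secP1}

Convergence in measure on a Borel set will mean convergence in measure on each of its compact subsets. For $\xi\neq0$, we set
$$B_\xi:=\{x\in U\mid D^+_\xi f(x)<+\infty\}.$$

\begin{lem}\label{line}
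There is a finite measurable function $f'_\xi$ on $B_\xi$ such that $f'_\xi\leq D_\xi^+f$ almost everywhere on $B_\xi$ and
$$\frac{f\circ\Phi^s_\xi-f}{s}\longrightarrow f'_\xi\quad\text{in measure on }B_\xi,\text{ as } s\to0,\ s\neq0.$$
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{line}}]
Since $f$ is continuous, $B_\xi$ is a countable union of compact sets $A$ of the following kind. For some integer $k$, we have $f(\Phi^s_\xi(x))\leq f(x)+ks$ for all $x\in A$ and $0\leq s\leq1/k$, and $A$ lies in a flow box of $Y_\xi$ whose orbits have time length less than $1/k$.

On each orbit of the box, parametrized by the time $t$, the function $f-kt$ is nonincreasing on the compact set of times at which the orbit is in $A$. It therefore extends to a monotone function on an interval. By the theorems of Lebesgue and Fubini, for almost every $x\in A$ the set $\{s\mid\Phi^s_\xi(x)\in A\}$ has density one at $0$, and the limit
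$$f'_\xi(x):=\lim_{s\to0,\ \Phi^s_\xi(x)\in A}\frac{f(\Phi^s_\xi(x))-f(x)}{s}$$
exists and is finite. (The corresponding upper and lower limits are Borel functions of $x$, because $A$ is compact and $f$ is continuous.) At such points, $f'_\xi(x)\leq D^+_\xi f(x)$.

The measure of $\{x\in A\mid\Phi^s_\xi(x)\notin A\}$ tends to zero with $s$. Hence the difference quotients converge to $f'_\xi$ in measure on $A$. The limits obtained for different sets $A$ agree almost everywhere on the overlaps, and the lemma follows.
\end{proof}

We shall use the following observation. Let $B$ be compact, let $F_s\to F$ in measure on $B$ with $F$ finite, and let $\Psi_s$ be diffeomorphisms defined near $B$ which tend to the identity in the $C^1$ topology. Then
\begin{equation}\label{compose}
F_s\circ\Psi_s\longrightarrow F\quad\text{in measure on }B.
\end{equation}
Indeed, $\Psi_s(x)\in B$ for all $x\in B$ outside a set whose measure tends to zero, the Jacobians of $\Psi_s$ tend to one, and $F\circ\Psi_s\to F$ in measure by Lusin's theorem.

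\begin{lem}\label{linear}
Let $\eta,\xi_1,\dots,\xi_r$ be nonzero vectors, and let $a_1,\dots,a_r$ be real numbers with $\sum_i a_i\xi_i=0$. Then $\sum_i a_if'_{\xi_i}(x)=0$ for almost every $x\in\bigcap_iB_{\xi_i}$ at which $\eta$ is wide.
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{linear}}]
For fixed $k$, condition (\ref{wide}) is closed in $x$. So it is enough to work on a compact set $B\subset\bigcap_iB_{\xi_i}$ on which (\ref{wide}) holds for $\eta$ with a fixed $k$. Note that $B\subset B_\eta$. Set
$$\Psi_s:=\Phi_{\xi_r}^{a_rs}\circ\dots\circ\Phi_{\xi_1}^{a_1s}.$$
By Lemma \ref{line}, (\ref{compose}) and a telescopic sum,
$$\frac{f\circ\Psi_s-f}{s}\longrightarrow\sum_i a_if'_{\xi_i}\quad\text{in measure on }B.$$
Since $\sum_i a_iY_{\xi_i}=0$, we have $\Psi_s(x)=x+O(s^2)$ uniformly on $B$. Let $s>0$ be small and put $\sigma:=s^{9/8}$. Then
$$|\Phi^\sigma_\eta(\Psi_s(x))-\Phi^\sigma_\eta(x)|=O(s^2)<s^{63/32}=\sigma^{7/4},$$
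and (\ref{wide}) gives $f\circ\Phi^\sigma_\eta\circ\Psi_s\leq f+k\sigma$ on $B$. We rewrite this as
$$\frac{f\circ\Psi_s-f}{s}\leq\frac{\sigma}{s}\left(k-\frac{f\circ\Phi^\sigma_\eta-f}{\sigma}\circ\Psi_s\right).$$
The expression in parentheses converges in measure to $k-f'_\eta$, while $\sigma/s\to0$. Therefore $\sum_i a_if'_{\xi_i}\leq0$ almost everywhere on $B$. Replacing each $a_i$ by $-a_i$ gives the opposite inequality.
\end{proof}

We can now prove Proposition \ref{P1}. Apply Lemmas \ref{line} and \ref{linear} to the countably many choices of rational vectors and rational coefficients. For almost every $x$ with a wide rational direction, the function $\xi\mapsto f'_\xi(x)$, defined on $\{\xi\in\Q^n\setminus\{0\}\mid x\in B_\xi\}$, is finite, is bounded above by $D^+_\xi f(x)$, and respects every $\Q$-linear relation. It extends to a $\Q$-linear map from $\Q^n$ to $\R$. Such a map has the form $\xi\mapsto p_x\cdot Y_\xi(x)$ for some covector $p_x$. The required inequality thus holds when $x\in B_\xi$. It is trivial when $\xi=0$ or $x\notin B_\xi$. \qed

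\section{Proof of Proposition \ref{P2}}\label{secP2}

Fix $x$, $y$, $\gamma$ and $u$ as in the statement. The norm $|u(t)|$ is equal almost everywhere to a positive constant. We translate the chart so that $x=0$, and we write the Taylor expansion
$$E(u+v)=Lv+Q(v,v)+C(v,v,v)+O(\|v\|^4),$$
where $L=d_uE$, and $Q$ and $C$ are symmetric. Set $W:=\mathrm{Im}\,L$ and
$$\Lambda:=\{\lambda\in W^\perp\mid\text{the bilinear form }\lambda\cdot Q\text{ has finite rank}\}.$$
This is a linear subspace of $T^*_xM$. Its annihilator $P:=\Lambda^\perp\subset T_xM$ contains $W$. We also set
$$\cN:=\{\omega\in L^2\mid L\omega=0,\ \langle u,\omega\rangle=0,\ \lambda\cdot Q(\omega,\cdot)=0\ \ \forall\lambda\in\Lambda\},$$
which is a closed subspace of finite codimension. We shall use twice that a bounded symmetric bilinear form has finite rank if it vanishes on a closed subspace of finite codimension.

Our first goal is to determine $\Lambda$. We begin with a fact about Volterra operators.

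\begin{lem}\label{volterra}
Let $a$ be a row vector with entries in $L^2([0,1])$, and let $b$ be a matrix with entries in $H^1([0,1])$. If the operator which maps $\delta\in L^2$ to the function $t\mapsto a(t)\int_0^tb(s)\delta(s)\dd s$ has finite rank, then $ab=0$ almost everywhere.
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{volterra}}]
After multiplying by the indicator function of $\{|a|\leq N\}$, we may assume that $a$ is bounded. For $w\in H^1$ with $w(0)=0$, the image of $\delta=\dot w$ is
$$t\longmapsto a(t)b(t)w(t)-a(t)\int_0^t\dot b(s)w(s)\dd s.$$
This formula defines a bounded operator of $w\in L^2$. Its range on a dense subspace is finite-dimensional, so it has finite rank. The integral term is a Hilbert--Schmidt operator. Multiplication by $ab$ is therefore a compact operator on $L^2$, which forces $ab=0$.
\end{proof}

\begin{lem}\label{brackets}
Let $\lambda\in\Lambda\setminus\{0\}$, and let $p(\cdot)$ be the abnormal lift of $\gamma$ with $p(1)=\lambda$.
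\begin{enumerate}[\rm(a)]
\item For almost every $t$, the covector $p(t)$ annihilates $S(\gamma(t),\dot\gamma(t))$.
\item Assume moreover that $\lambda\cdot C(\omega,\omega,\omega)=0$ for all $\omega\in\cN$. Then $\lambda$ annihilates $\Delta^3(x)$. If $m=2$, it annihilates $\Delta^4(x)$.
\end{enumerate}
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{brackets}}]
Here $X_1,\dots,X_m$ is the orthonormal frame along $\gamma$. For a word $I$ in the letters $1,\dots,m$, we define $X_{kI}:=[X_k,X_I]$ inductively. For $v$ near $u$, let $p^v$ be the solution of $\dot p=\sum_k v_k\vec h_k(p)$ above $\gamma_v$ whose final value is $\lambda$, viewed as a constant covector in the chart. Put $h^v_I(t):=p^v(t)\cdot X_I(\gamma_v(t))$. The derivative of the function $p\mapsto p\cdot X_I$ along $\vec h_k$ is $p\cdot X_{kI}$, so that
\begin{equation}\label{hdot}
\dot h_I^v=\sum_k v_k\,h^v_{kI}.
\end{equation}
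We denote by $\partial_\delta$ the derivative with respect to $v$ in the direction $\delta$, and we omit the superscript when $v=u$. Since (\ref{adjoint}) holds at every $v$ near $u$, differentiation gives
\begin{equation}\label{QC}
2\lambda\cdot Q(\delta',\delta'')=\int_0^1\sum_i\delta_i''\,\partial_{\delta'}h_i\dd t,\qquad
6\lambda\cdot C(\delta,\delta',\delta'')=\int_0^1\sum_i\delta_i''\,\partial_\delta\partial_{\delta'}h_i\dd t .
\end{equation}

Let $R^v(t)$ be the linearized flow along $p^v$, from time $0$ to time $t$. We identify its source with $\R^{2n}$ by a chart of $T^*M$ near $p(0)$. Let $a^v_I(t)$ be the differential of $p\mapsto p\cdot X_I$ at $p^v(t)$, composed with $R^v(t)$. Let $b^v(t)$ be the matrix with columns $R^v(t)^{-1}\vec h_k(p^v(t))$, and let $\zeta^v:L^2\to\R^{2n}$ be the differential of $v\mapsto p^v(0)$. These objects depend smoothly on $v$, the first two with values in $H^1$. The variation of constants formula gives
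\begin{equation}\label{duhamel}
\partial_{\delta'}h^v_I(t)=a^v_I(t)\Bigl(\zeta^v\delta'+\int_0^tb^v(s)\delta'(s)\dd s\Bigr),\qquad a_I^vb^v=(h^v_{1I},\dots,h^v_{mI}).
\end{equation}

We deduce the following rule. Fix $\delta\in L^2$ and finitely many functions $\alpha_I,\beta_I\in L^2([0,1])$. Then
\begin{equation}\label{rule}
\begin{gathered}
\text{if }\ \delta'\longmapsto\sum_I\bigl(\alpha_I\,\partial_{\delta'}h_I+\beta_I\,\partial_\delta\partial_{\delta'}h_I\bigr)\ \text{ has finite rank,}\\
\text{then }\ \sum_I\bigl(\alpha_I\,h_{lI}+\beta_I\,\partial_\delta h_{lI}\bigr)=0\ \text{ a.e., for every }l.
\end{gathered}
\end{equation}
Indeed, by (\ref{duhamel}) and the product rule, the operator in question differs by an operator of finite rank from
$$\delta'\longmapsto\sum_I(\alpha_Ia_I+\beta_I\partial_\delta a_I)\int_0^tb\,\delta'\dd s+\sum_I\beta_Ia_I\int_0^t(\partial_\delta b)\,\delta'\dd s.$$
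We apply Lemma \ref{volterra}, with the two rows placed side by side and with $b$ placed above $\partial_\delta b$. This gives $\sum_I(\alpha_Ia_Ib+\beta_I\partial_\delta(a_Ib))=0$, which is the conclusion of (\ref{rule}).

\smallskip
(a) We have $h_i=0$, because $\lambda\in W^\perp$. By (\ref{QC}), each operator $\delta'\mapsto\partial_{\delta'}h_i$ has finite rank, so (\ref{rule}) gives $h_{ki}=0$ for all $k,i$. By (\ref{hdot}), the time derivative of $\partial_{\delta'}h_i$ is then
$$\sum_k\bigl(\delta'_kh_{ki}+u_k\,\partial_{\delta'}h_{ki}\bigr)=\sum_ku_k\,\partial_{\delta'}h_{ki},$$
and this is again an operator of finite rank in $\delta'$. By (\ref{rule}), $\sum_ku_kh_{lki}=0$ almost everywhere, for all $l,i$. This proves (a).

\smallskip
(b) By polarization, $\lambda\cdot C$ vanishes on $\cN\times\cN\times\cN$. Fix $\delta\in\cN$. The bilinear form $\lambda\cdot C(\delta,\cdot,\cdot)$ has finite rank, and by (\ref{QC}) so does each operator $\delta'\mapsto\partial_\delta\partial_{\delta'}h_i$. By (\ref{rule}),
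\begin{equation}\label{third1}
\partial_\delta h_{ki}=0,\qquad\forall\delta\in\cN.
\end{equation}
By (\ref{hdot}) and (\ref{third1}), the time derivative of $\partial_\delta\partial_{\delta'}h_i$ is
$$\sum_k\bigl(\delta_k\,\partial_{\delta'}h_{ki}+u_k\,\partial_\delta\partial_{\delta'}h_{ki}\bigr).$$
It has finite rank in $\delta'$, so (\ref{rule}) gives
\begin{equation}\label{third2}
\sum_k\bigl(\delta_k\,h_{lki}+u_k\,\partial_\delta h_{lki}\bigr)=0,\qquad\forall\delta\in\cN.
\end{equation}
We now let $\delta$ vary. By (\ref{third1}), the operator $\delta\mapsto\partial_\delta h_{ki}$ has finite rank, so (\ref{rule}) gives $h_{lki}=0$ for all $l,k,i$. These functions are continuous, hence $\lambda$ annihilates $\Delta^3(x)$.

Next, (\ref{third2}) now says that $\delta\mapsto\sum_ku_k\partial_\delta h_{lki}$ vanishes on $\cN$. A last application of (\ref{rule}) gives $\sum_ku_kh_{jlki}=0$ almost everywhere, for all $j,l,i$. If $m=2$, this reads $u_1h_{jl12}=u_2h_{jl12}=0$. Since $u\neq0$ almost everywhere, $h_{jl12}$ vanishes identically, and $\lambda$ annihilates $\Delta^4(x)$.
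\end{proof}

Since $x$ is admissible, Lemma \ref{brackets} leaves two possibilities.

\smallskip
\noindent\textbf{Case I:} $\Lambda=\{0\}$ and $P=T_xM$.

\smallskip
\noindent\textbf{Case II:} $\Lambda=\R\lambda$ is a line, $P$ is equal to $\Delta^2(x)$ or to $\Delta^3(x)$, and the cubic form $\kappa(\omega):=\lambda\cdot C(\omega,\omega,\omega)$ does not vanish identically on $\cN$.

\smallskip
Indeed, suppose that $\Lambda\neq\{0\}$. By (a), the geodesic $\gamma$ is flat, so (H1) fails. By (a) and continuity, $\Lambda$ annihilates $\Delta^2(x)$, and it annihilates $\Delta^3(x)$ if $m=2$. Thus $P$ is the hyperplane $\Delta^2(x)$ under (H2), and the hyperplane $\Delta^3(x)$ under (H3). By (b) and admissibility, $\kappa$ is not zero on $\cN$.

In both cases, $P$ is spanned by an initial segment of $Y_1(x),\dots,Y_n(x)$. Note also that $Q(\omega,\omega')\in P$ for all $\omega,\omega'\in\cN$. We may therefore define
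$$G:\cN\times L^2\longrightarrow P,\qquad G(\omega,\delta):=Q(\omega,\omega)+L\delta .$$

\begin{lem}\label{path}
There are a finite-dimensional subspace $F\subset\cN\times L^2$ and a continuous path $\theta\mapsto\chi(\theta)=(\omega(\theta),\delta(\theta))\in F$, $\theta\in[0,1]$, such that $G$ is constant along $\chi$ and $G|_F:F\to P$ is a submersion at every point of $\chi$. In Case II, they can be chosen so that $\kappa(\omega(0))\,\kappa(\omega(1))<0$.
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{path}}]
Let $r:=\dim P/W$. For $\omega,\omega'\in\cN$, let $q(\omega,\omega')$ be the class of $Q(\omega,\omega')$ in $P/W$. It suffices to find a finite-dimensional subspace $F_1\subset\cN$ and a path $\omega(\cdot)$ in $F_1$, along which the map $\omega\mapsto q(\omega,\omega)$ from $F_1$ to $P/W$ is constant and submersive, and which satisfies the sign condition in Case II. Indeed, we then choose $F_2\subset L^2$ such that $L:F_2\to W$ is an isomorphism, we set $F:=F_1\times F_2$, and we define $\delta(\theta)\in F_2$ by
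$$L\delta(\theta)=Q(\omega(0),\omega(0))-Q(\omega(\theta),\omega(\theta)).$$

Choose $\omega_1\in\cN\setminus\{0\}$, with $\kappa(\omega_1)\neq0$ in Case II. If $r=0$, the segment from $\omega_1$ to $-\omega_1$ is a suitable path. From now on, $r\geq1$.

If $\cN'\subset\cN$ is a closed subspace of finite codimension, then the vectors $q(\omega,\omega)$ with $\omega\in\cN'$ span $P/W$. Otherwise there would be $\lambda'\in W^\perp\setminus\Lambda$ such that $\lambda'\cdot Q$ vanishes on $\cN'$. This form would have finite rank, contrary to the definition of $\Lambda$.

Let $N:=1+r(r+2)$. By the preceding paragraph, we can choose $\omega_2,\dots,\omega_N\in\cN$ one after the other, so that
$$\langle\omega_i,\omega_j\rangle=0\quad\text{and}\quad q(\omega_i,\omega_j)=0\qquad\text{for } i\neq j,$$
and so that the vectors $q_i:=q(\omega_i,\omega_i)$, $2\leq i\leq N$, split into $r+2$ bases of $P/W$. Set also $q_1:=q(\omega_1,\omega_1)$, and let $F_1$ be the span of the $\omega_i$. In the coordinates $\omega=\sum_it_i\omega_i$, we have
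$$q(\omega,\omega)=\sum_it_i^2q_i .$$
This map is a submersion wherever at most one $t_i$ vanishes.

Let $\Omega_i$ be the set of combinations of the $q_j$, $j\neq i$, with strictly positive coefficients. It is the interior of the convex cone generated by these vectors. Any $r+1$ of the sets $\Omega_i$ have a common point: one of the $r+2$ bases involves none of the corresponding indices, and the open cone over this basis is contained in each of these sets. By Helly's theorem, the open set $\Omega:=\bigcap_i\Omega_i$ is nonempty.

The set of $t\in(0,\infty)^N$ with $\sum_it_i^2q_i\in\Omega$ is open. It is nonempty, as one sees by adding a small positive multiple of $q_1$ to a point of $\Omega\subset\Omega_1$. Pick $t$ in this set. In Case II, we choose it so that $\kappa(\sum_it_i\omega_i)\neq0$, which is possible because this polynomial in $t$ is not zero.

For each $i$, there are numbers $a_j$, with $a_i=0$ and $a_j>0$ for $j\neq i$, such that $\sum_ja_jq_j=\sum_jt_j^2q_j$. Move the vector $(t_j^2)_j$ along the segment to $(a_j)_j$, keeping the signs of the $t_j$. Then move back along the same segment, with the sign of $t_i$ reversed. During this move, $q(\omega,\omega)$ is constant and only $t_i$ ever vanishes. Performing the move for $i=1,\dots,N$ in turn joins $t$ to $-t$. Since $\kappa$ is odd, the resulting path has all the required properties.
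\end{proof}

We can now prove Proposition \ref{P2}. Fix $\delta_0$ and $\varepsilon$. The properties in Lemma \ref{path} are preserved when $(\omega,\delta)$ is replaced by $(\tau\omega,\tau^2\delta)$ with $\tau>0$. Taking $\tau$ small, we may assume that the constant value $w$ of $G$ along $\chi$ satisfies $|w|<\varepsilon/2$, and that
\begin{equation}\label{small}
\tfrac12\|\omega\|^2+|\langle u,\delta\rangle|<\varepsilon/2
\end{equation}
on a bounded neighborhood $\mathcal O$ of $\chi([0,1])$ in $F$.

In Case II, choose a vector $e$ with $\lambda\cdot e=1$, and let $\pi$ be the projection onto $P$ along $e$. In Case I, let $\pi$ be the identity and $e:=0$. For $(\omega,\delta)\in\mathcal O$ and $s>0$ small, consider the control
$$v_s:=u+\sqrt s\,\omega+s(\delta_0+\delta).$$
The point $E(v_s)$ is a smooth function of $(\sqrt s,\omega,\delta)$. Since $L\omega=0$, we have
$$E(v_s)=s\bigl(L\delta_0+G(\omega,\delta)\bigr)+s^{3/2}\bigl(2Q(\omega,\delta_0+\delta)+C(\omega,\omega,\omega)\bigr)+O(s^2).$$
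In Case II, the covector $\lambda$ annihilates the first term, and $\lambda\cdot Q(\omega,\cdot)=0$. Therefore, as $s\to0$,
$$G_s:=s^{-1}\pi E(v_s)-L\delta_0\longrightarrow G,\qquad \kappa_s:=s^{-3/2}\lambda\cdot E(v_s)\longrightarrow\kappa,$$
in the $C^1$ topology on $\mathcal O$. The second statement concerns Case II only.

Let $J(\theta):P\to F$ be a right inverse of the differential of $G|_F$ at $\chi(\theta)$, chosen continuously in $\theta$. Fix $\rho>0$ small. For all small $s$ and all $\theta$, the map
$$\{h\in P\mid|h|\leq\rho\}\ni h\longmapsto G_s\bigl(\chi(\theta)+J(\theta)h\bigr)$$
is well defined, its differential is within $1/2$ of the identity, and its value at $0$ is within $\rho/4$ of $w$. By the contraction principle, it takes each value $w'\in P$ with $|w'-w|<\rho/4$ at a unique point $h(\theta)$, which depends continuously on $\theta$. So $G_s=w'$ along the continuous path $\chi(\theta)+J(\theta)h(\theta)$, which lies in $\mathcal O$.

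In Case II, if $\rho$ and $s$ are small enough, the values of $\kappa_s$ at the two ends of this path have opposite signs, and their moduli are at least some $\beta>0$ independent of $s$ and $w'$. In Case I, put $\beta:=1$. By the intermediate value theorem, for all small $s$, every point
\begin{equation}\label{box}
z=s(L\delta_0+w')+\sigma e,\qquad w'\in P,\quad|w'-w|<\rho/4,\quad|\sigma|\leq\beta s^{3/2},
\end{equation}
is equal to $E(v_s)$ for some $(\omega,\delta)\in\mathcal O$. Using (\ref{energy}), (\ref{small}) and $\langle u,\omega\rangle=0$, we get, for such $z$ and small $s$,
\begin{align*}
c(z,y)\leq\tfrac12\|v_s\|^2&=c(x,y)+s\bigl(\langle u,\delta_0+\delta\rangle+\tfrac12\|\omega\|^2\bigr)+O(s^{3/2})\\
&\leq c(x,y)+s\bigl(\langle u,\delta_0\rangle+\varepsilon\bigr).
\end{align*}

Finally, $P$ is spanned by an initial segment of the frame $Y$ at $x$. So there is $\xi\in\Q^n\setminus\{0\}$ with
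$$Y_\xi(x)\in P\qquad\text{and}\qquad|Y_\xi(x)-L\delta_0-w|<\min\{\rho/8,\varepsilon/2\}.$$
In particular, $|Y_\xi(x)-L\delta_0|<\varepsilon$. Since $\Phi^s_\xi(x)=sY_\xi(x)+O(s^2)$ and $s^{7/4}=o(s^{3/2})$, every $z$ with $|z-\Phi^s_\xi(x)|<s^{7/4}$ has the form (\ref{box}) when $s$ is small. This proves Proposition \ref{P2}. \qed

\section{End of the proof of Theorem \ref{main}}\label{secend}

We return to the function $f$ defined in (\ref{potential}).

\begin{lem}\label{unique}
For almost every $x$ which satisfies one of {\rm(H1)--(H3)}, exactly one geodesic is optimal for $x$, and it is normal. In particular, $\Gamma(x)$ is a singleton.
\end{lem}

\begin{proof}[\textbf{Proof of Lemma \ref{unique}}]
We may assume that $x$ is admissible. We may also assume that $x$ lies outside the negligible sets given by Proposition \ref{P1} for $f$ and the countably many frames of $\mathcal F$. Fix $Y\in\mathcal F$ adapted at $x$. If no nonconstant geodesic is optimal for $x$, there is nothing to prove.

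Let $\gamma$ be any nonconstant geodesic which is optimal for $x$, with initial point $y$ and control $u$. Since $y\in\Gamma(x)$,
\begin{equation}\label{support}
f(z)-f(x)\leq c(z,y)-c(x,y),\qquad\forall z\in M.
\end{equation}
Hence the vectors $\xi$ given by Proposition \ref{P2} are wide for $f$ at $x$. Proposition \ref{P1} then provides a covector $p_x$, which does not depend on $\gamma$. For every $\delta_0$ and $\varepsilon$, the corresponding $\xi$ satisfies
$$p_x\cdot Y_\xi(x)\leq D^+_\xi f(x)\leq\langle u,\delta_0\rangle+\varepsilon,\qquad|Y_\xi(x)-d_uE(\delta_0)|<\varepsilon .$$
Letting $\varepsilon\to0$, and then replacing $\delta_0$ by $-\delta_0$, we obtain $p_x\cdot d_uE=\langle u,\cdot\rangle$. Thus $\gamma$ is normal and $\gamma(t)=\exp_x(-(1-t)p_x)$. So there is only one nonconstant optimal geodesic.

It remains to exclude that the constant path is also optimal. In that case, (\ref{support}) holds with $y=x$. The fields $Y_1,\dots,Y_m$ are horizontal, so $c(\Phi^s_\xi(x),x)=O(s^2)$ when $Y_\xi=\pm Y_i$ with $i\leq m$. For these $\xi$ we get $p_x\cdot Y_\xi(x)\leq D^+_\xi f(x)\leq0$. Hence $p_x$ annihilates $\Delta(x)$, and the Hamiltonian trajectory through $p_x$ is constant. This contradicts the fact that $\gamma$ is nonconstant.
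\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $\alpha$ be an optimal plan, and let $(K_j)$ be an increasing sequence of compact sets which exhausts $M$, with $\alpha(K_1\times K_1)>0$. The normalized restriction $\alpha_j$ of $\alpha$ to $K_j\times K_j$ is optimal between its own marginals \cite[Theorem 4.6]{Vil08}. Its first marginal is absolutely continuous with respect to $\mu$. By Kantorovich duality for a continuous cost on a compact space \cite[Theorem 5.10]{Vil08}, there is a continuous function $\psi_j$ on $K_j$ such that $y\in\Gamma_j(x)$ for $\alpha_j$-almost every $(x,y)$. Here $\Gamma_j$ is associated with $(K_j,\psi_j)$ as in (\ref{potential}).

By Lemma \ref{unique}, the plan $\alpha_j$ is carried by a graph. Moreover, $\alpha_j$-almost every pair is joined by a unique minimizing geodesic, which is normal. Let $(\alpha_x)$ be the disintegration of $\alpha$ with respect to $\mu$. For $\mu$-almost every $x$ and all large $j$, the restriction of $\alpha_x$ to $K_j$ is a multiple of a Dirac mass. So $\alpha_x$ is itself a Dirac mass, and $\alpha$ is induced by a measurable map $T$ with the stated properties.

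If $T$ and $T'$ induce two optimal plans, the average of these plans is optimal. It is therefore also induced by a map, so that $T=T'$ $\mu$-almost everywhere.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cases}}]
By Lemma \ref{growth}, we have $\dim\Delta^k(x)\geq\min\{n,m+k-1\}$ for almost every $x$. So (H2) holds almost everywhere if $m\geq n-2$, which proves (ii). For $n\leq5$, the only other possibility is $(m,n)=(2,5)$, and then (H3) holds almost everywhere. This proves (i).

For (iii), let $\gamma$ be a flat geodesic ending at $x$, with lift $p(\cdot)$ and control $u$. Choose times $t_j\to1$ such that $p(t_j)$ annihilates $S(\gamma(t_j),\dot\gamma(t_j))$ and $u(t_j)$ converges to some $\bar u\neq0$. In the limit, the nonzero covector $p(1)$ annihilates $S(x,\sum_i\bar u_iX_i(x))$. Hence (H1) holds at every point where the condition in (iii) is satisfied.

For (iv), we use the theorem of Chitour, Jean and Tr\'elat \cite{CJT06}. For $m\geq2$, there is an open dense set of distributions of rank $m$ for which every nontrivial singular curve has corank one and is of minimal order. Corank one means that the abnormal lift $p(\cdot)$ is unique up to a scalar factor. Minimal order implies that, for almost every $t$, the covector $p(t)$ does not annihilate $\Delta^2(\gamma(t))$ if $m\geq3$, and does not annihilate $\Delta^3(\gamma(t))$ if $m=2$. In both cases no geodesic is flat, so (H1) holds everywhere.
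\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{sard}}]
By Lemma \ref{unique} with $K=\{y\}$, almost every $x$ is joined to $y$ by a unique minimizing geodesic, which is normal. Write $x=\exp_y(p_0)$, where $p_0$ is an initial covector of this geodesic. Near $p_0$, the map $\exp_y$ factors smoothly through the end-point mapping. If the geodesic is singular, then $x$ is a critical value of $\exp_y$. By Sard's theorem, such points form a negligible set.
\end{proof}

\appendix

\section{Proof of Lemma \ref{growth}}\label{app}

Fix $k\geq1$, $r<n$ and a frame $Y\in\mathcal F$ built from $X_1,\dots,X_m$, such that $Y_1,\dots,Y_r$ are brackets of length at most $k$. Let $Z$ be the Borel set of points $x$ in the domain of $Y$ at which
$$\Delta^{k+1}(x)=\Delta^k(x)=\mathrm{Span}\{Y_1(x),\dots,Y_r(x)\}.$$
The exceptional set of the lemma is covered by countably many sets of this form, so it is enough to show that $Z$ is negligible.

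We claim that every iterated bracket $V=\sum_i\phi_iY_i$ of $X_1,\dots,X_m$ satisfies $\phi_i=0$ almost everywhere on $Z$ for all $i>r$. This is clear for brackets of length one. Assume that it holds for $V$. The set $\{\phi_i=0,\ d\phi_i\neq0\}$ is a hypersurface, so we also have $d\phi_i=0$ almost everywhere on $Z$ for $i>r$. Consequently, for almost every $x\in Z$,
$$[X_j,V](x)=\sum_{i\leq r}\bigl((X_j\phi_i)\,Y_i+\phi_i\,[X_j,Y_i]\bigr)(x)\in\Delta^{k+1}(x)=\Delta^k(x).$$
The claim follows by induction on the length. Applied to $V=Y_n$, for which $\phi_n=1$, it gives $\cL^n(Z)=0$. \qed

\end{document}
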